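\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{fact}{Fact}

\title[Systolic Inequalities For Riemannian Spheres]{SYSTOLIC INEQUALITIES FOR RIEMANNIAN SPHERES:\\ A COUNTEREXAMPLE IN HIGHER DIMENSIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C22, 53C23, 57R80}
\keywords{Riemannian spheres, closed geodesics, systolic inequalities, collapsing, convex functions}

\begin{document}

\begin{abstract}
C.~Croke proved that the length of the shortest closed geodesic on a Riemannian two-sphere is bounded in terms of the area. Whether the volume gives such a bound on spheres of higher dimension is the central case of a question of M.~Gromov. We show that it does not. For every $d\ge 30$ and every $L>0$ there is a smooth Riemannian metric on $S^d$ such that (1) the volume is one, and (2) every nonconstant closed geodesic is longer than $L$. The main step is the construction of a collapsed family of tori whose second fundamental forms do not vanish in any short closed direction. Its boundary is turned into a sphere by surgery and then capped by a convex ball.
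\end{abstract}

\maketitle

\section{Introduction}

Let $\ell(g)$ denote the least length of a nonconstant closed geodesic of a Riemannian metric $g$. On the two-sphere, $\ell(g)$ is at most $31$ times the square root of the area. This theorem of C.~Croke \cite{Croke} is the simply connected counterpart of the inequalities of Loewner and Pu.

In dimension $d$, M.~Gromov \cite{Gromov} proved $\ell(g)\le C(d)\vol(g)^{1/d}$ for essential manifolds. The geodesic he finds is noncontractible. He asked whether the inequality holds on all closed manifolds once contractible geodesics are admitted. The central case is the following.

\vspace{1ex}
\noindent\emph{Is there a constant $C(d)$ such that every Riemannian metric $g$ on the sphere $S^d$ satisfies $\ell(g)\le C(d)\vol(g)^{1/d}$?}

\vspace{1ex}
\noindent This is recorded as open for all $d\ge3$ in \cite{DH}. The inequality holds for convex hypersurfaces \cite{Treibergs,Croke}, and near the round metric it holds with the sharp constant \cite{AB}. It holds for all metrics if closed geodesics are replaced by geodesic loops \cite{Sabourau}, by stationary one-cycles \cite{NR}, or by loops with angle close to $\pi$, with a constant depending on the angle \cite{Rotman}. In \cite{Rotman}, R.~Rotman suggests that it may fail for closed geodesics. The analogous inequality does fail for general contact forms \cite{ABHS,Saglam}, and the volume of a three-sphere does not control its sweepouts by closed curves \cite{AC}. Neither result excludes short closed geodesics of a Riemannian metric.

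We answer the question negatively for every $d\ge30$. For all large integers $q$ we construct a metric $g$ on $S^d$ with
\[
\vol(g)\le \frac{C}{q}\qquad\text{and}\qquad \ell(g)\ge\frac{c}{(\log q)^2},
\]
see Theorem \ref{thm} in Section \ref{sec:answer}. The same holds on every exotic sphere of these dimensions. We have not tried to optimize the number $30$, and we obtain nothing about spheres of lower dimension or about bounds in terms of the diameter.

Our starting point is an idea of V.~Bangert and N.~R\"ottgen \cite{BR}. They construct a convex four-ball that contains a complete geodesic but no closed one. A convex function confines all closed geodesics to a flat torus, and the second fundamental form of this torus vanishes only in an irrational direction. We apply this idea to a family of tori parametrized by a ball. The tori are collapsed, in the manner of Cheeger and Gromov \cite{CG}, in directions that change from place to place. This makes the volume small and creates many short closed lines on the tori. We arrange that the second fundamental form vanishes on none of them, and a convex function takes care of the cap that closes the manifold.

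Three further ingredients are needed. First, the set on which a given closed line is long must have the homotopy type of the whole parameter space, since otherwise Morse theory produces a geodesic. We achieve this by letting the metric depend on a long circle, which we call a \emph{clock}, and by using that the mapping torus of a constant map is homotopy equivalent to a circle. Second, a quadratic form with rationally independent coefficients sends different closed lines to different values of an auxiliary coordinate, where the s-cobordism theorem removes their critical points separately. Third, to obtain a sphere we must fill every circle of the torus by a disc, including the clock. This can be done with small volume where the circle is short, whereas a clock has to be long where it is in use. We therefore use two clocks, each of which keeps the volume small while the other is collapsed.

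\tableofcontents

\section{Convex Functions and Families of Flat Tori}\label{sec:prelim}

Closed geodesics are always nonconstant. We use two ways of excluding them. The first is classical.

\begin{fact}\label{fact:convex}
A smooth function with positive semidefinite Hessian is constant on every closed geodesic in its domain. Such a geodesic cannot meet a point where the Hessian is positive definite. \hfill$\qed$
\end{fact}

For a metric of the form $dr^2+g_r$ one has $\nabla^2r=\frac12\partial_rg_r$, so Fact \ref{fact:convex} applies to monotone families $g_r$.

The second concerns metrics $\bar g+G$ on $U\times\R^N/\Lambda$. Here $\bar g$ is a metric on a domain $U\subset\R^m$, $\Lambda$ is a lattice, and $G=G_b$ is a scalar product on $\R^N$ depending smoothly on $b\in U$. The second fundamental form of the torus over $b$ vanishes on $h\in\R^N$ exactly if $b$ is a critical point of the function $G(h,h)$. The next lemma is a version of Yorke's estimate for periods \cite{Yorke}. Its constant does not depend on the size of the tori.

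\begin{lemma}\label{lem:yorke}
For every $m$ and $C$ there is $\varepsilon>0$ with the following property. Let $\lambda\ge1$. Suppose that $C^{-1}\le\bar g\le C$, and that all partial derivatives of order $j=1,2$ satisfy
\[
|\partial^j\bar g|\le C\lambda^j,\qquad |(\partial^jG)(v,v)|\le C\lambda^jG(v,v)\quad\text{for all }v\in\R^N.
\]
Then every closed geodesic of length $\ell\le\varepsilon/\lambda$ lies over a single point $b$, and there is $h\in\Lambda\setminus\{0\}$ such that $b$ is a critical point of $G(h,h)$ with value $\ell^2$.
\end{lemma}

\begin{proof}
Let $(b,\varphi)$ be the geodesic, parametrized by arclength. The momentum $p=G\dot\varphi$ is constant. With $V=G^{-1}(p,p)$ and the Christoffel symbols $\Gamma$ of $\bar g$ we have
\begin{equation}\label{eq:reduced}
\ddot b=-\Gamma(\dot b,\dot b)-\tfrac12\,\bar g^{-1}dV,\qquad \bar g(\dot b,\dot b)+V(b)=1 .
\end{equation}
The symmetric matrices $G^{-1/2}(\partial^jG)G^{-1/2}$ have norm at most $C\lambda^j$. Hence $|\partial^jV|\le C'\lambda^jV\le C'\lambda^j$ along the curve, where $C'$ denotes constants depending only on $m$ and $C$. Differentiating \eqref{eq:reduced} gives
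\[
|\dddot b|\le C'\bigl(\lambda^2|\dot b|+\lambda|\ddot b|\bigr).
\]
Since $\dot b$ and $\ddot b$ have mean zero, $\max|\dot b|\le\ell\max|\ddot b|$ and
\[
\max|\ddot b|\le\ell\max|\dddot b|\le C'(\lambda^2\ell^2+\lambda\ell)\max|\ddot b| .
\]
If $\lambda\ell$ is small, it follows that $b$ is constant. Then $\dot\varphi$ is constant, and \eqref{eq:reduced} gives $0=dV=-(dG)(\dot\varphi,\dot\varphi)$ at $b$. Take $h=\ell\dot\varphi$.
\end{proof}

\section{The Example}\label{sec:example}

Fix $d\ge30$ and put $k=d-21\ge9$. From now on $c$ and $C$ denote positive constants that depend only on $d$, and $q$ is a large integer. We set
\[
\eta=q^{-6},\qquad \lambda=(\log q)^2,\qquad u(y)=20-y^2/2 .
\]
An integer $P\le Cq^2$ will be specified below. Let
\[
\Lambda=(P\Z\times\Z^9)^2\subset\R^{20},\qquad \T=\R^{20}/\Lambda .
\]
We write vectors in $\R^{20}$ as $h=(h^1,h^2)$ with $h^\alpha=(h^\alpha_0,\dots,h^\alpha_9)$. The coordinates on $\T$ are $\varphi^\alpha_i$, and the two \emph{clocks} are $\theta_\alpha=\varphi^\alpha_0\in\R/P\Z$.

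The parameter space is a ball $Y\subset\R^k\times\R$, independent of $q$, with coordinates $(z,y)$, where
\[
z=(x_1,x_2,s,t,z')\in\R^2\times\R^2\times\R\times\R\times\R^{k-6}.
\]
Choose a smooth convex body $D_0\subset\R^k$, symmetric under $t\mapsto-t$, whose part with $|t|\le8$ is the product of $[-8,8]$ with the ball of radius $20k$ about $0\in\R^{k-1}$. Let $D_1$ be its closed $1$-neighborhood. Choose a smooth convex body $D$, symmetric under $t\mapsto-t$ and under $y\mapsto-y$, such that
\[
\bigl(D_0\times[-3,3]\bigr)\cup\bigl(D_1\times[-2,2]\bigr)\subset D\subset D_1\times[-3,3].
\]
Let $r$ be the euclidean distance to $D$ and $Y=\{r\le3\}$. On $Y$ we have $|y|\le6$, hence $u(y)\ge2$. Outside $D$ the euclidean metric has the form $dr^2+e_r$. Replace it by $dr^2+e_{a(r)}$, where $a\ge0$ is smooth, $a(r)=r$ near $0$, and $a$ is constant for $r\ge1$. This defines a metric $\bar g$ on $Y$. It is still euclidean where $z\in D_0$, since $\partial D$ is flat there.

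On $\T\times Y$ we consider a metric $g=\bar g+G$, where $G$ is a scalar product on $\R^{20}$ depending smoothly on $(\theta_1,\theta_2,z,y)$. It will have the following properties.

\begin{enumerate}[(G1)]
\item Each clock direction is $G$-orthogonal to the other $19$ coordinate directions. For $t\ge2$, $G$ does not depend on $\theta_1$, and for $t\le-2$ it does not depend on $\theta_2$. The coefficient of $d\theta_1^2$ lies in $[1,C]$ for $t\le3$, and that of $d\theta_2^2$ lies in $[1,C]$ for $t\ge-3$.
\item We have $\sqrt{\det G}\le Cq^{-5}$, and $|(\partial^jG)(v,v)|\le C\lambda^jG(v,v)$ for $j=1,2$.
\item For $h\in\Lambda\setminus\{0\}$, the function $G(h,h)$ has no critical value less than $1$.
\item We have $\partial_rG\le0$ for $r>0$.
\item Number the coordinates of $\T$ as $\varphi_1,\dots,\varphi_{20}$. There are points $z_1,\dots,z_{20}\in D_0$, at distance at least $1$ from each other and from $\partial D_0$, such that
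\[
G=G_j(z)+\eta^2u(y)I\quad\text{on}\quad U_j=\{|z-z_j|<1/20,\ y>1\}.
\]
Here $G_j$ is diagonal with $C^2$-norm at most $C$, its $j$-th entry is zero, and its other diagonal entries are at least $c$.
\end{enumerate}

The last two properties will be used in Section \ref{sec:answer}. The first three give

\begin{proposition}\label{prop:open}
If $G$ satisfies (G1)--(G3), then $(\T\times Y,g)$ has volume at most $C/q$ and contains no closed geodesic of length less than $c/\lambda$.
\end{proposition}

\begin{proof}
The volume is at most $CP^2q^{-5}\le C/q$. A closed geodesic of length less than $c/\lambda$ lies in one of the sets $\{|t|<3\}$, $\{t>2\}$, $\{t<-2\}$. On the first set we regard both clocks as coordinates of the base, on the second only $\theta_2$, and on the third only $\theta_1$. The geodesic is too short to wind around these clocks, so we may replace them by real coordinates. By (G1) and (G2), Lemma \ref{lem:yorke} applies. It yields a critical value less than $1$, contrary to (G3).
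\end{proof}

We construct $G$ from a finite collection of labelled boxes. A \emph{box} in a product of lines and circles $\R/P\Z$ is a product of points, compact intervals and whole circles, where the points and the endpoints of the intervals are integers. Its \emph{label} is a positive semidefinite quadratic form with integer coefficients. A box is \emph{active} for a vector $h$ if its label does not vanish on $h$.

We begin with one clock and with forms in nine variables $h_1,\dots,h_9$. Let $\Pi=[0,9]\times[0,1]$ and $v_j=(j,0)\in\Pi$ for $1\le j\le9$. A \emph{frame} is a finite collection of labelled points and segments in $\Pi$. The \emph{standard frame} consists of the points $v_j$ with labels $h_j^2$. Let $(a_1,b_1),\dots,(a_p,b_p)$ be all pairs of coprime integers with $1\le a\le q$ and $1\le|b|\le q$. For $i\ne l$, the \emph{move} $(i,l)$ is the following sequence of $2p+3$ frames.
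\begin{itemize}
\item The first is the standard frame.
\item The second is the standard frame together with the three segments of the polygonal arc $v_i,(i,1),(l,1),v_l$, each labelled $h_l^2$.
\item The others arise from the standard frame by giving $v_i$ in turn the labels
\[
h_i^2+h_l^2,\ \ (a_1h_i+b_1h_l)^2,\ \ h_i^2+h_l^2,\ \dots,\ (a_ph_i+b_ph_l)^2,\ \ h_i^2+h_l^2 .
\]
\end{itemize}
List the $72$ moves so that those with the same $l$ are consecutive. This gives $P=72(2p+3)\le Cq^2$ frames. Multiply the members of the $m$-th frame by $[m-1,m]$. We call the resulting collection of labelled boxes in $A=(\R/P\Z)\times\Pi$ the \emph{ring}. Let $R(h)$ be the union of its boxes that are active for $h$.

\begin{lemma}\label{lem:ring}
If $h\in\Z^9$ and $0<|h|\le q$, then $R(h)\hookrightarrow A$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Let $S=\{j:h_j\ne0\}$. Cut the circle in the middle of the first frame of each move. Over each cut point, $R(h)$ consists of the points $v_j$ with $j\in S$. Consider the piece of $R(h)$ between the cut in the move $(i,l)$ and the next cut.

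If $l\notin S$, the piece consists of unbroken strands, one for each $j\in S$. Here we use that all $a_\nu$ are nonzero.

If $l\in S$ and $i\notin S$, there is in addition the arc times a unit interval, followed by a segment over $v_i$. This segment is unbroken because all $b_\nu$ are nonzero, and it ends before the next cut. The additional part collapses into the strand $l$.

If $i,l\in S$, the arc joins the strand $i$ to the strand $l$. Afterwards the strand $i$ is interrupted exactly once, because $a_\nu h_i+b_\nu h_l=0$ for exactly one $\nu$.

Relative to its two ends, the piece is therefore homotopy equivalent to the mapping cylinder of a map $S\to S$. In the third case this map sends $i$ to $l$ and fixes the other elements. In the other cases it is the identity. For fixed $l\in S$ the composition of the moves $(i,l)$ is constant. Hence $R(h)$ is homotopy equivalent to the mapping torus of a constant map of $S$. This is a circle with some arcs attached, each at one end, and the circle runs once around $\R/P\Z$.
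\end{proof}

Now let $X=(\R/P\Z)^2\times\R^k$, with coordinates $(\theta_1,\theta_2,z)$. Put $\sigma_1=1$ and $\sigma_2=-1$. For $\alpha\in\{1,2\}$, $\beta=3-\alpha$ and $i\in\{0,\dots,9\}$ we take the following labelled boxes in $X$. In all of them $z'=0$ and $x_1,x_2\in\Pi$. There are no restrictions other than those listed.
\begin{enumerate}[(B1)]
\item $(\theta_\alpha,x_\alpha)$ lies in a given box of the ring, and $(s,\sigma_\beta t)$ lies in a given one of the sets $[0,9]\times[-1,4]$, $\{i\}\times[4,5]$. The label is that of the box of the ring, evaluated on $(h^\alpha_1,\dots,h^\alpha_9)$.
\item $(s,\sigma_\alpha t)\in[0,9]\times[1,4]$, with label $|h^\alpha|^2$.
\item $(s,\sigma_\alpha t)\in\{i\}\times[4,6]$, with label $|h^\alpha|^2-(h^\alpha_i)^2$.
\item $(s,\sigma_\alpha t)\in\{i\}\times[5,6]$, with label $|h^\beta|^2$.
\end{enumerate}
Thus both rings are present at $t=0$. As $t$ increases, the first ring ends, while the second keeps the volume small. On the branch $s=i$ the circle $\varphi^1_i$ then takes over this task, and the second ring can end as well. For $i=0$ this circle is the first clock.

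Fix a smooth function $\kappa:\R\to[0,1]$ with $\kappa=1$ on $(-\infty,0]$, $\kappa=0$ on $[1,\infty)$, $\kappa'<0$ on $(0,1)$, and $\kappa(\tau)=e^{-1/(1-\tau)}$ for $\tau<1$ close to $1$. To a box $B=\prod I_j$ with label $Q_B$ we assign the weight
\begin{equation}\label{eq:weight}
w_B(b)=\prod_j\kappa\bigl(10\dist(b_j,I_j)\bigr),\qquad b\in X .
\end{equation}
With $H_\alpha(h)=(h^\alpha_0)^2+q^{-2}\sum_{i=1}^9(h^\alpha_i)^2$ we define a family of quadratic forms on $X$ by
\begin{equation}\label{eq:Phi}
\Phi=\sum_Bw_BQ_B+\kappa\bigl(10(t-3)\bigr)H_1+\kappa\bigl(10(-t-3)\bigr)H_2 ,
\end{equation}
and we write $F_h=\Phi(h)$. In the appendix we deduce from Lemma \ref{lem:ring} that for every $h\in\Lambda\setminus\{0\}$ there is $\psi_h\in C^\infty(X)$ with the following properties.
\begin{enumerate}[(F1)]
\item For $t\ge2$, $\psi_h$ does not depend on $\theta_1$, and for $t\le-2$ it does not depend on $\theta_2$.
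\item $\psi_h$ is nonincreasing along the outer normal rays of $D_0$.
\item For every $\delta>0$, the function $F_h+\delta\psi_h$ has no critical point in $\{F_h<1\}$.
\end{enumerate}

The functions $\psi_h$ do not depend quadratically on $h$. The coordinate $y$ allows us to use them nevertheless. Let $Q$ be a quadratic form on $\R^{20}$ with $|Q(h)|<|h|^2/4$ for $h\ne0$, whose monomials are $(h^1_0)^2$, $(h^2_0)^2$ and all quadratic monomials in the other $18$ variables, and whose coefficients are linearly independent over $\mathbb{Q}$. Put
\[
y_h=Q(h)/|h|^2\in(-1/4,1/4).
\]
Suppose $h,h'\in\Lambda$ are primitive and $y_h=y_{h'}$. Then each of these monomials takes the same rational value on $h/|h|$ and on $h'/|h'|$. So $h'$ arises from $\pm h$ by changing signs of clock components.

There are finitely many primitive $h\in\Lambda$ with $\eta|h|<1$. Let $\mathcal H$ contain one of them for each value of $y_h$ that occurs. For $h\in\mathcal H$ choose smooth functions $\xi_h\ge0$ with pairwise disjoint supports in $(-1,1)$, such that $\xi_h=1$ near $y_h$. Fix $\nu\in C^\infty_c((-1,1))$ with $|\nu'|\le1$ and $\nu(y)=y$ for $|y|\le1/4$. We define
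\begin{equation}\label{eq:G}
G=\Phi+\eta^2E,\qquad E=\bigl(u(y)+\delta\Psi\bigr)I+\nu(y)Q,\qquad \Psi=\sum_{h\in\mathcal H}\xi_h(y)\psi_h .
\end{equation}

\begin{proposition}\label{prop:G}
If $\delta=\delta(q)>0$ is sufficiently small, then $G$ satisfies (G1)--(G5).
\end{proposition}

\begin{proof}
We take $\delta$ so small that $\delta\Psi$ has $C^2$-norm at most $1/2$ on $\T\times Y$. Then $E\ge I$, and $E$ has $C^2$-norm at most $C$. Every point lies in the supports of at most $C$ weights. The labels of the ring do not involve the clock components, so (G1) follows from (B1)--(B4), \eqref{eq:Phi} and (F1).

For (G5), assign to the coordinate $\varphi^\alpha_i$ the point $z=(0,0,i,6\sigma_\alpha,0)$. Within distance $1/20$ of it, $\Phi$ consists of $H_\beta$ and of the terms (B3) and (B4) belonging to $\alpha$ and $i$, whose weights are at least $c$. For $y>1$ we have $E=u(y)I$.

Next we prove (G2). The choice of $\kappa$ implies that each coefficient function $w$ in \eqref{eq:Phi} satisfies
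\[
|\partial^jw|\le Cw(1+|\log w|)^{2j}\le C\lambda^j(w+q^{-14}),\qquad j=1,2.
\]
All labels are at most $Cq^2I$, and $q^{-12}I=\eta^2I\le G$. This gives the bounds on the derivatives.

Each term of $\Phi$ involves only one of $h^1$, $h^2$. Hence $G\le G^1\oplus G^2$, where $G^\alpha$ is the sum of $C\eta^2I$ and the terms involving $h^\alpha$. At any point, the terms (B1) in $G^\alpha$ involve at most two of the variables, and at most one label $(a_\nu h_i+b_\nu h_l)^2$ occurs among them. All other labels are bounded. Thus $\det G^\alpha\le Cq^2$ everywhere. By symmetry we may assume $t\ge0$. If $t\le4.9$, then only (B1) and $H_2$ contribute to $G^2$ besides $C\eta^2I$, so that $\det G^2\le Cq^2(q^{-2})^7=Cq^{-12}$. If $t\ge4.9$, then at most one box (B3) contributes to $G^1$, so that $\det G^1\le C\eta^2=Cq^{-12}$. In both cases $\det G\le Cq^{-10}$.

For (G3) it suffices to consider primitive $h$ with $\eta|h|<1$. Changing signs of clock components does not change $G(h,h)$, so we may assume $h\in\mathcal H$. We have
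\[
\partial_yG(h,h)=\eta^2|h|^2\bigl(\nu'(y)y_h-y+\delta\,\partial_y\Psi\bigr).
\]
The function $\nu'(y)y_h-y$ vanishes only at $y_h$, and $\partial_y\Psi=0$ near $y=y_h$. By compactness, if $\delta$ is small, then for each of the finitely many $h\in\mathcal H$ all critical points of $G(h,h)$ lie in $\{y=y_h\}$. On this hypersurface $G(h,h)$ is the sum of $F_h+\delta\eta^2|h|^2\psi_h$ and a constant. Since $G(h,h)\ge F_h$, (G3) follows from (F3).

Finally consider an outer normal ray of $D$. By convexity and symmetry, $|t|$ and $|y|$ are nondecreasing along it. Hence the last two terms of \eqref{eq:Phi} are nonincreasing, and so is $E=u(y)I$ where $|y|\ge1$. A ray that meets the support of some $w_B$ is parallel to the $y$-axis, so $w_B$ is constant on it. A ray that meets $\{|y|<1\}$ has constant $y$ and projects into an outer normal ray of $D_0$, so $E$ is nonincreasing on it by (F2). This proves (G4).
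\end{proof}

\section{An answer to Gromov's question for spheres}\label{sec:answer}

We can now prove the main result.

\begin{theorem}\label{thm}
Let $d\ge30$. For every sufficiently large integer $q$ there is a smooth Riemannian metric $g$ on $S^d$ with
\[
\vol(g)\le C/q\qquad\text{and}\qquad\ell(g)\ge c/(\log q)^2,
\]
where $c,C>0$ depend only on $d$. In particular, $\ell(g)^d/\vol(g)$ is unbounded on the space of Riemannian metrics on $S^d$.
\end{theorem}

The proof starts from $(\T\times Y,g)$, which has dimension $20+k+1=d$. In Step 1 we fill the circle $\varphi_j$ by discs over $U_j$, where it is the only short circle. Step 2 shows that this creates no short closed geodesic, and Step 3 that the result is a ball. In Step 4 we close this ball by a convex cap.

\begin{proof}[Proof of Theorem \ref{thm}]
\hfill

{\bfseries Step 1:} We modify $\T\times Y$ over the disjoint sets $U_1,\dots,U_{20}$.

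\noindent By (G5), the metric on $\T\times U_j$ has the form
\[
g=\gamma+\eta^2u(y)\,d\varphi_j^2 ,
\]
where $\gamma$ is a metric on the quotient $Z_j$ of $\T\times U_j$ by the circle $\varphi_j$. In the given coordinates $c\le\gamma\le C$, and $\gamma$ has $C^2$-norm at most $C$. Moreover $\gamma=dy^2+\gamma_y$ with $\partial_y\gamma_y\le0$.

Let $\rho_0=1/100$. Fix, independently of $q$, a closed convex set $K_j\subset\R^{k+j-1}\times\R$ with smooth boundary that is contained in $\{(v,y):|v|\le\rho_0,\ y\ge3\}$ and agrees with this set for $y\ge7/2$. Let $\Omega_j\subset Z_j$ be given by
\[
\bigl((z-z_j,\varphi_1,\dots,\varphi_{j-1}),\,y\bigr)\in K_j,
\]
with $\varphi_{j+1},\dots,\varphi_{20}$ unrestricted. Near $\Omega_j$ and outside its interior, let $\rho$ be the euclidean distance to $\Omega_j$, let $\operatorname{pr}$ be the nearest point projection to $\partial\Omega_j$, and let $\gamma_0$ be the metric induced on $\partial\Omega_j$ by the euclidean one. Here $\partial\Omega_j$ means the hypersurface corresponding to $\partial K_j$. Since upward translation maps $K_j$ into itself, $\partial_y\rho\le0$. For $y\ge7/2$ we have $\partial_y\rho=0$.

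Let $P_j\in\{1,P\}$ be the period of $\varphi_j$ and put $\zeta=\kappa(2\rho/\rho_0-1)$. We delete the part of $\T\times U_j$ over $\Omega_j$, and on the rest we use the metric $\gamma'+f^2d\varphi_j^2$, where
\begin{equation}\label{eq:handle}
\gamma'=(1-\zeta)\gamma+\zeta\,(d\rho^2+\operatorname{pr}^*\gamma_0),\qquad
\frac1{f^2}=\frac{1-\zeta}{\eta^2u(y)}+\zeta\left(\frac1{\eta^2}+\frac{P_j^2}{4\pi^2\rho^2}\right).
\end{equation}
For $\rho\ge\rho_0$ nothing has changed. For $\rho\le\rho_0/2$ we have
\[
f=\frac{2\pi\rho}{P_j}\left(1+\frac{4\pi^2\rho^2}{\eta^2P_j^2}\right)^{-1/2}.
\]
Thus $d\rho^2+f^2d\varphi_j^2$ extends smoothly to a disc with polar coordinates $(\rho,2\pi\varphi_j/P_j)$. We add the centers of these discs, which form a copy of $\partial\Omega_j$. Doing this for all $j$ we obtain a compact Riemannian manifold $W$ with boundary.

Since $f\le C\eta$, the modified parts have volume at most $CP^2\eta$. So $\vol(W)\le C/q$ by Propositions \ref{prop:open} and \ref{prop:G}. Over $U_j$, the set $\{1\le r\le3\}$ is given by $4\le y\le6$. There $\rho$ does not depend on $y$, and $\gamma_0$ is a product with $dy^2$. By (G4) and \eqref{eq:handle}, the part $\{1\le r\le3\}$ of $W$ is therefore a collar $\partial W\times[1,3]$ with metric
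\begin{equation}\label{eq:collar}
dr^2+g_r,\qquad\partial_rg_r\le0 .
\end{equation}

{\bfseries Step 2:} $W$ contains no closed geodesic of length less than $c/\lambda$.

\noindent By Proposition \ref{prop:open}, such a geodesic must meet $\{\rho\le\rho_0\}$ for some $j$. It then stays over $U_j$.

Suppose first that it meets $\{\rho\le\rho_0/4\}$. Then it stays in $\{\rho<\rho_0/2\}$, which is the Riemannian product of $\partial\Omega_j$ and a disc. On the disc $f$ has positive derivative, so $\rho^2$ has positive definite Hessian. By Fact \ref{fact:convex} the projection of the geodesic to the disc is constant. But $\partial\Omega_j$ is the product of a compact part of the fixed hypersurface $\partial K_j$ with circles of length at least $1$. It has no closed geodesic shorter than $c$.

Otherwise the geodesic lies in $\{\rho>\rho_0/4\}$. Since $\eta P_j\le C$, both $\gamma'$ and $f/\eta$ lie between $c$ and $C$ on this set and have $C^2$-norm at most $C$. Lemma \ref{lem:yorke}, with a circle as fiber, gives a critical point of $f$. However, $f$ has none. Regarded as a function of two independent variables $\rho$ and $y$, the expression for $f^{-2}$ in \eqref{eq:handle} is nonincreasing in $\rho$, because $u\ge1$. Where $\zeta<1$ it has positive derivative in $y$, and then $\partial_y\rho\le0$ implies $\partial_y(f^{-2})>0$. Where $\zeta=1$, the differential of $f^{-2}$ is a nonzero multiple of $d\rho$.\vspace{1ex}

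{\bfseries Step 3:} $W$ is diffeomorphic to a closed ball.

\noindent Let $W_j$ be the result of the first $j$ modifications. They are invariant under translations of $\varphi_{j+1},\dots,\varphi_{20}$. So $W_j$ is the product of the corresponding $(20-j)$-torus with a manifold $Y_j$, where $Y_0=Y$.

Assume that $Y_{j-1}$ is a ball. The $j$-th modification removes from it the standard half-ball $K_j\cap\{y\le6\}$. What remains is, after rounding corners, a ball $Y'$ whose boundary contains the disc $\Delta=\partial K_j\cap\{y\le6\}$. By construction,
\[
Y_j\cong(S^1\times Y')\cup_{S^1\times\Delta}(D^2\times\Delta).
\]
Here $S^1\times Y'$ is a ball with a $1$-handle, and $D^2\times\Delta$ is a $2$-handle whose attaching circle $S^1\times\{\mathrm{pt}\}$ runs over the $1$-handle exactly once. The handles cancel, so $Y_j$ is a ball. By induction, so is $W=Y_{20}$.\vspace{1ex}

{\bfseries Step 4:} We attach the cap.

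\noindent Identify $W$ with the standard ball, and let $g_*$ be the unit round metric on $\partial W=S^{d-1}$. Choose a smooth function $a:[1,4]\to[0,\infty)$ with $a'<0$ and $a(r)=4-r$ near $4$, so small that $a^2g_*<g_3$. Prolong the collar \eqref{eq:collar} to $S^{d-1}\times[1,4)$ and give it the metric $dr^2+\hat g_r$, where
\[
\hat g_r=\kappa(r-2)\,g_r+\bigl(1-\kappa(r-2)\bigr)a(r)^2g_* .
\]
The first term is omitted for $r\ge3$. Adding one point at $r=4$ we obtain a smooth metric on $S^d$, which agrees with that of $W$ on $\{r\le2\}$.

We have $\partial_r\hat g_r\le0$ for $1\le r<4$, and $\partial_r\hat g_r$ is negative definite for $2<r<4$. In particular the volume of $\{r\ge2\}$ is at most twice that of $\{1\le r\le2\}$. So the total volume is at most $C/q$.

The function $(4-r)^2$ is smooth on $\{r>1\}$, including the added point. Its Hessian
\[
2\,dr^2-(4-r)\,\partial_r\hat g_r
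\]
is positive semidefinite, and positive definite on $\{r>2\}$. A closed geodesic of length less than $1$ that meets $\{r>2\}$ stays in $\{r>1\}$, which Fact \ref{fact:convex} forbids. The closed geodesics in $\{r\le2\}$ have length at least $c/\lambda$ by Step 2. This completes the proof.
\end{proof}

\begin{remark}
In Step 4 one may identify $\partial W$ with $S^{d-1}$ by any diffeomorphism. By the h-cobordism theorem every homotopy sphere of dimension $d\ge30$ is a union of two balls along their boundaries. So Theorem \ref{thm} holds on all of them. Taking Riemannian products, one sees that the volume bound also fails on $S^d\times N$ for every closed manifold $N$.
\end{remark}

\begin{remark}
By \cite{NR}, these spheres contain nontrivial stationary one-cycles of length at most $Cq^{-1/d}$. So the shortest closed geodesic on $S^d$ can be longer than the shortest stationary one-cycle by an arbitrarily large factor. This is a quantitative analogue, on a closed manifold, of the gap between closed geodesics and stationary varifolds found in \cite{BR}.
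\end{remark}

\section{Appendix}\label{sec:appendix}

It remains to construct the functions $\psi_h$. We use the smooth s-cobordism theorem \cite{Kervaire,Milnor}, relative to the side boundary, in the following form.

\begin{fact}\label{fact:scob}
Let $V$ be a compact connected manifold with corners, of dimension at least $6$, with free abelian fundamental group. Let $\partial V$ consist of two disjoint connected faces $\partial_0V$, $\partial_1V$ and a possibly empty side $S$. Suppose that $\partial_1V\hookrightarrow V$ is a homotopy equivalence and that $\partial_0V\hookrightarrow V$ induces an isomorphism of fundamental groups. Let $\psi$ be a smooth function near $\partial V$ that equals $0$ on $\partial_0V$, equals $\tau>0$ on $\partial_1V$, and lies strictly between these values elsewhere. If neither $\psi$ nor $\psi|_S$ has critical points, then some smooth function on $V$ without critical points agrees with $\psi$ near $\partial V$.
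\end{fact}

Indeed, $\psi|_S$ makes $S$ a product. By duality $V$ is an h-cobordism, and the Whitehead group of a free abelian group vanishes \cite{BHS}. Hence the product structure of $S$ extends to $V$. By the uniqueness of collars, the projection to $[0,\tau]$ can be made to agree with $\psi$ near $\partial V$.

\begin{lemma}\label{lem:psi}
For every $h\in\Lambda\setminus\{0\}$ there is $\psi_h\in C^\infty(X)$ satisfying (F1)--(F3).
\end{lemma}

\begin{proof}
If $H_1(h)\ge1$ and $H_2(h)\ge1$, then $F_h\ge1$ everywhere and we take $\psi_h=0$. By symmetry we may therefore assume $H_2(h)<1$. Note that $H_\alpha(h)<1$ implies $h^\alpha_0=0$ and $|h^\alpha|<q$. In this case either $h^\alpha=0$ or Lemma \ref{lem:ring} applies to $h^\alpha$.

We call the sets $J=\{2\}$ and $J=[7/2,\infty)$ \emph{admissible}. If also $H_1(h)<1$, then their negatives and $J=[-2,2]$ are admissible as well. A subscript $J$ denotes the intersection with $\{t\in J\}$. Let $X^0=(\R/P\Z)^2\times D_0$, and let $L$ be the union of the boxes (B1)--(B4) that are active for $h$. As the labels take integer values on $h$, we have $F_h\ge1$ on $L$.\vspace{1ex}

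{\bfseries Step 1:} For admissible $J$, the inclusion $L_J\hookrightarrow X^0_J$ is a homotopy equivalence.

\noindent Let $\Sigma$ be the projection of $L_J$ to the $(s,t)$-plane. For $J=\{\pm2\}$ and $J=[-2,2]$, the boxes (B1) and (B2) show that $\Sigma=[0,9]\times J$. For $J=[7/2,\infty)$, the set $\Sigma$ consists of $[0,9]\times[7/2,4]$ and some of the segments $\{i\}\times[4,6]$. To see this, note that an active box (B4) over $\{i\}\times[5,6]$ forces $h^2\ne0$, and then active boxes (B1) lie over $\{i\}\times[4,5]$. The remaining case is symmetric. Thus $\Sigma$ is always contractible.

The fiber of $L_J$ over a point of $\Sigma$ is one of the subcomplexes
\[
A\times A,\quad R(h^1)\times A,\quad A\times R(h^2),\quad \bigl(R(h^1)\times A\bigr)\cup\bigl(A\times R(h^2)\bigr)
\]
of $A\times A$, and Lemma \ref{lem:ring} applies to each $R(h^\alpha)$ that occurs. In each case the inclusion into $A\times A$ is a homotopy equivalence. In the last case this holds because it holds for the two sets and for their intersection $R(h^1)\times R(h^2)$. The fiber is constant over each open cell of the half-integer grid. Induction over these cells shows that $L_J\hookrightarrow A\times A\times\Sigma$ is a homotopy equivalence, and the claim follows.\vspace{1ex}

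{\bfseries Step 2:} We define the function near $L$.

\noindent Define $\tilde w_B$ as in \eqref{eq:weight}, with $5$ in place of $10$, and put
\[
\psi^0=1-\prod_{B\text{ active}}(1-\tilde w_B),\qquad F^0=\sum_Bw_BQ_B(h),\qquad Z=-\sum_j\sin(2\pi b_j)\,\partial_{b_j}.
\]
The vector field $Z$ moves each coordinate towards the nearest integer. Hence $Zw_B\ge0$ and $Z\tilde w_B\ge0$, and $Z\tilde w_B>0$ where $0<\tilde w_B<1$. We conclude that $L=\{\psi^0=1\}$ and
\begin{equation}\label{eq:Z}
ZF^0\ge0,\qquad Z\psi^0>0\ \text{ on }\{0<\psi^0<1\}.
\end{equation}
Choose $\tau\in(0,1)$ such that $\psi^0>\tau$ on the compact support of $F^0$. Put
\[
N=\{\psi^0\ge\tau\},\qquad V=X^0\cap\{\psi^0\le\tau\},\qquad\partial_1V=\{\psi^0=\tau\},\qquad\partial_0V=\partial X^0 .
\]

We check that $V_J$ satisfies the topological hypotheses of Fact \ref{fact:scob} for admissible $J$. The field $Z$ is tangent to the hypersurfaces $t=\pm2$ and $t=\pm7/2$. By \eqref{eq:Z}, its flow lines identify $N_J\setminus L_J$ with $(\partial_1V)_J\times[\tau,1)$. In particular the sets $\{\psi^0\ge\tau'\}_J$ with $\tau\le\tau'<1$ are deformation retracts of $N_J$. They form a neighborhood basis of the polyhedron $L_J$, so $L_J\hookrightarrow N_J$ is a homotopy equivalence. By Step 1, so is $N_J\hookrightarrow X^0_J$.

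The spaces $(\partial_1V)_J$ and $V_J$ are deformation retracts of $N_J\setminus L_J$ and $X^0_J\setminus L_J$. Since $L\subset\{z'=0\}$ has codimension at least three, both are connected, and their fundamental groups map isomorphically onto $\pi_1(X^0_J)=\Z^2$. The same is true of $(\partial_0V)_J$, because $(\partial D_0)_J$ is simply connected. Excision in the universal cover of $X^0_J$ gives
\[
H_*\bigl(\widetilde{V_J},\widetilde{(\partial_1V)_J}\bigr)=H_*\bigl(\widetilde{X^0_J},\widetilde{N_J}\bigr)=0 .
\]
By Whitehead's theorem, $(\partial_1V)_J\hookrightarrow V_J$ is a homotopy equivalence.

For $t\ge2$ all these sets and functions are independent of $\theta_1$. So for $J\subset[2,\infty)$ the same conclusions hold after dividing by this circle, with $\Z$ in place of $\Z^2$. The quotients have dimension at least $k\ge9$. The same remark applies to $t\le-2$ and $\theta_2$.\vspace{1ex}

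{\bfseries Step 3:} We extend the function over $V$.

\noindent Put $\psi=\psi^0$ on and near $N$. On and near the closure of $X\setminus X^0$, let $\psi$ be the signed distance from $z$ to $\partial D_0$, positive inside $D_0$. On a neighborhood of the slabs $2\le|t|\le7/2$, these functions and $F^0$ do not depend on $t$.

Apply Fact \ref{fact:scob} to the quotient of $V_{\{2\}}$ by the circle $\theta_1$. Use the resulting function, independently of $t$, on a neighborhood of the slab $2\le t\le7/2$. Then apply Fact \ref{fact:scob} to the quotient of $V_{[7/2,\infty)}$, whose side is the part with $t=7/2$. This defines $\psi$ for $t\ge2$, independently of $\theta_1$.

If $H_1(h)<1$, define $\psi$ for $t\le-2$ in the same way, independently of $\theta_2$. Then apply Fact \ref{fact:scob} to $V_{[-2,2]}$, and put $\psi_h=\psi$. If $H_1(h)\ge1$, then $F_h\ge1$ for $t\le3$, and we put $\psi_h=(1-\kappa(t-2))\psi$, extended by zero for $t\le2$. In both cases $\psi_h=\psi$ on the open set $\{F_h<1\}$.

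Property (F1) holds by construction. So does (F2), since $\kappa(t-2)$ is constant on each outer normal ray of $D_0$. To prove (F3), consider a point with $F_h<1$. It does not lie in $L$. If it lies in $N$, then $d(F^0+\delta\psi)\ne0$ by \eqref{eq:Z}. If it lies outside $N$, the same holds because $F^0$ vanishes near the point and $d\psi\ne0$. Finally, $F_h-F^0$ is a function of $t$ whose derivative vanishes unless $3\le|t|\le3.1$. In that range $F^0+\delta\psi$ does not depend on $t$. Hence $d(F_h+\delta\psi_h)\ne0$.
\end{proof}

\end{document}
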